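\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\val}{val}
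\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\ev}{ev}

\title{Integrality Gaps Imply Hardness for\\ Every CSP of Finite VC Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the approximability of Constraint Satisfaction Problems (CSPs) whose variables range over an \emph{infinite} domain, such as a line, the leaves of a tree, or a Euclidean space. Over finite domains, \citet{R08} showed that one semidefinite program (SDP) determines the approximability of every CSP. Over infinite domains, tight results were known for particular families, notably ordering CSPs \citep{GHMRC} and phylogenetic CSPs \citep{CM}.

Our main theorem extends Raghavendra's hardness result to \emph{every} CSP of finite VC dimension: each integrality gap of the basic SDP is an NP-hardness gap, even against solutions that use the whole infinite domain. We give a matching algorithm for all such CSPs that are invariant under an amenable group with finitely many orbits on tuples. This includes temporal CSPs, Allen's interval algebra, and tree CSPs with equalities. We also prove that every self-similar CSP of finite VC dimension is approximation resistant. Orderings and phylogenies are special cases, and so is every scale- and translation-invariant semialgebraic predicate on $\bbR^d$ that holds on a nonempty open set.

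The hypothesis is the right one. Unless $P=NP$, integrality gaps imply hardness for all CSPs definable in the models of a first-order theory if and only if the theory is NIP. The main new tool is a decoupling theorem for relations of bounded VC dimension on correlated product spaces. Our reductions start from the recently announced Unique Games Theorem.
\end{abstract}

\section{Introduction}

Many algorithmic tasks ask us to place $n$ items in a space so as to agree with local, possibly contradictory, observations. In ranking the space is a line. In phylogenetics and hierarchical clustering it is the set of leaves of a tree \citep{Aho}. In temporal reasoning the items become intervals, and in metric learning they become points of $\bbR^d$. Each task is a CSP, but the number of values that a solution uses can grow with $n$.

For a fixed finite alphabet, approximability is understood. \citet{R08} proved that every integrality gap of the \emph{basic SDP} gives a matching hardness result under the Unique Games Conjecture \citep{Khot}, and that the SDP can be rounded up to its gap. The constants in his reduction depend on the size of the alphabet, so it gives no bound on solutions over an infinite domain.

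Two broad infinite families have been treated since. \citet{GHMRC} showed that no efficient algorithm beats a random permutation on an ordering CSP. \citet{CM} showed that none beats a biased random tree on Triplet Reconstruction or any other phylogenetic CSP. Both proofs compress a solution by cutting a linear order into a few intervals, and both concern problems where a random assignment is optimal. They leave a general question open:
\begin{center}
\emph{For which infinite domains does the theory of optimal approximation survive?}
\end{center}

\subsection{Our Contributions}

We show that the dividing line is VC dimension. A CSP $\Gamma$ is a finite set of payoff functions $P:D^k\to[0,1]$, each taking finitely many rational values. The domain $D$ is an arbitrary nonempty set.

\begin{definition}
A \emph{slice} of $\Gamma$ is a set $\{a\in D: P(b_1,\dots,b_{i-1},a,b_{i+1},\dots,b_k)=t\}$, for some $P\in\Gamma$, position $i$, elements $b_j\in D$ and value $t$. The \emph{VC dimension of $\Gamma$} is the VC dimension of the family of all slices.
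\end{definition}

The VC dimension is finite for finite domains, orders and trees. It is finite for all semialgebraic payoffs on $\bbR^d$, and hence for linear equations and inequalities over $\mathbb Z$ or $\bbR$.

We write $\opt(\calI)$ for the optimum of an instance over all of $D$, and $\sdp(\calI)$ for the supremum of its basic SDP values over finite subdomains (Section~\ref{sec:prelim}). The problem $\Gap_\Gamma(c,s)$ is to distinguish $\opt(\calI)\ge c$ from $\opt(\calI)\le s$. Our hardness results use the statement of the Unique Games Theorem, proved in a recent preprint \citep{UG}. A reader who prefers not to rely on it may read ``NP-hard'' as ``UG-hard.''

\subsection{Result I: Every Integrality Gap is a Hardness Result}

\begin{tcolorbox}
\begin{theorem}\label{thm:hard}
Let $\Gamma$ have finite VC dimension. If some instance $\calJ$ has $\sdp(\calJ)\ge c$ and $\opt(\calJ)\le s$, then $\Gap_\Gamma(c-\eps,s+\eps)$ is NP-hard for every $\eps>0$.
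\end{theorem}
\end{tcolorbox}

The theorem assumes no order, symmetry or computability of the domain.

\subsection{Result II: Matching Algorithms}

Define the \emph{gap curve} $s_\Gamma(c)=\inf\{\opt(\calJ):\sdp(\calJ)\ge c\}$, for those $c$ where such a $\calJ$ exists. By Theorem~\ref{thm:hard}, it is NP-hard to achieve $s_\Gamma(c)+\eps$ on instances of value $c-\eps$. We match this bound in two settings.

Call $\Gamma$ \emph{amenable} if its payoffs are invariant under an amenable group of permutations of $D$ that has finitely many orbits on $D^k$. Finite-domain CSPs are amenable, with the trivial group. So are all CSPs definable in an $\omega$-categorical ordered Ramsey structure \citep{KPT}, a standard setting for infinite-domain CSPs. Examples of finite VC dimension include all temporal CSPs \citep{BK}, Allen's interval algebra, and the phylogeny CSPs of \citet{BJP}. These problems allow equality constraints, and a random assignment is not optimal for them in general.

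Say that $\Gamma$ has a \emph{polynomial domain} if in time $n^{O(1)}$ we can write down the payoffs on a finite set $D_n\subseteq D$ such that every $n$-element subset of $D$ has a payoff-preserving map into $D_n$. Boolean combinations of difference constraints $x-y\le t$ over $\mathbb Z$ are an example.

\begin{tcolorbox}
\begin{theorem}\label{thm:alg}
Fix $\eps>0$.

\textup{I.} If $\Gamma$ is amenable and has finite VC dimension, then a randomized polynomial-time algorithm finds, for every instance $\calI$, a solution of expected value at least $s_\Gamma(\opt(\calI)-\eps)-\eps$.

\textup{II.} If $\Gamma$ has a polynomial domain, then it has finite VC dimension, and $\Gap_\Gamma(c+\eps,s)$ is in $P$ for all $s<s_\Gamma(c)$.
\end{theorem}
\end{tcolorbox}

The algorithm in part I outputs values from a fixed finite subset of $D$, which depends only on $\Gamma$ and $\eps$. The algorithm in part II solves the gap problem but does not output a solution.

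\subsection{Result III: From Trees to All Self-Similar CSPs}

A \emph{biased random assignment} draws the variables independently from a finitely supported distribution $\rho$ on $D$. It may choose $\rho$ after seeing the fraction $\lambda_P$ of constraints that use each payoff $P$. Such assignments guarantee, up to any $\eps>0$, the value
\[
\alpha(\Gamma)=\inf_{\lambda}\ \sup_{\rho}\ \sum_{P\in\Gamma}\lambda_P\,\E_{a_1,\dots,a_k\sim\rho}\,P(a_1,\dots,a_k).
\]
As in \citet{CM}, $\Gamma$ is \emph{approximation resistant} if $\Gap_\Gamma(1-\eps,\alpha(\Gamma)+\eps)$ is NP-hard for all $\eps>0$.

\begin{definition}\label{def:self}
Let $X=\Gamma\times[k]$. We call $\Gamma$ \emph{self-similar} if for every $h$ there is a map $\varphi:X^h\to D$ with the following property. If the strings $x_1,\dots,x_k$ have a common prefix, followed by the letters $(P,1),\dots,(P,k)$ respectively, then $P(\varphi(x_1),\dots,\varphi(x_k))=1$.
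\end{definition}

\begin{tcolorbox}
\begin{theorem}\label{thm:res}
Every self-similar CSP of finite VC dimension is approximation resistant.
\end{theorem}
\end{tcolorbox}

This contains the resistance theorems for ordering and phylogenetic CSPs. It also applies to geometry.

\begin{corollary}\label{cor:geo}
Suppose that every payoff of $\Gamma$ is a semialgebraic function on $(\bbR^d)^k$, is invariant under translations and positive scalings, and equals $1$ on a nonempty open set. Then $\Gamma$ is approximation resistant.
\end{corollary}

Thus every satisfiable predicate built from strict distance comparisons and orientations of simplices by conjunction and disjunction is resistant. The threshold can be unexpected. For the planar constraint ``$a$ is inside the triangle $bcd$,'' it is $(1-q_*)/4$, where $q_*\approx0.38$ is the rectilinear crossing constant.

\subsection{Result IV: Finite VC Dimension is the Exact Boundary}

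\begin{tcolorbox}
\begin{theorem}\label{thm:conv}
Let $E\subseteq D\times D$ be any relation whose sections have infinite VC dimension. There are a CSP $\Gamma$ whose payoffs are Boolean combinations of $E$, an instance $\calJ$ with $\sdp(\calJ)=1$ and $\opt(\calJ)\le s$, and an $\eps>0$ such that $s+\eps<1-\eps$ and $\Gap_\Gamma(1-\eps,s+\eps)$ is in $P$.
\end{theorem}
\end{tcolorbox}

A first-order theory is \emph{NIP} if every formula defines a family of finite VC dimension. \citet{Simon} proved that a theory which is not NIP has a model in which some binary relation on single elements, definable with parameters, has infinite VC dimension. Theorems~\ref{thm:hard} and~\ref{thm:conv} therefore give a dichotomy.

\begin{corollary}
Assume $P\ne NP$. A theory is NIP if and only if the conclusion of Theorem~\ref{thm:hard} holds for every CSP definable with parameters in one of its models.
\end{corollary}

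\paragraph{Further Related Work.}
Linear equations over $\mathbb Z$ and $\bbR$ were treated by reductions specific to them \citep{GR,OWZ}. \citet{ACL} derive hardness for triplet and quadruplet distance comparisons from Maximum Acyclic Subgraph. \citet{YM} gives algorithms for satisfiable and nearly satisfiable ordering CSPs, a regime that our additive $\eps$ does not reach. Polynomial-size subdomains were used for exact satisfiability by \citet{BMT}. We know of no earlier result that derives tight inapproximability from VC dimension.

\section{Technical Contributions and Challenges}

Our reduction is Raghavendra's, and the novelty is in its analysis. There are three obstacles.

\medskip
\noindent\textbf{There Are No Intervals to Cut.} The coarse solutions of \citet{GHMRC} and \citet{CM}, and the bucketing of \citet{AMW}, use a linear order. A natural substitute is the regularity lemma for bounded VC dimension \citep{AFN,LS,CS}. It compresses a solution to a constant alphabet, with small error on \emph{independent} inputs.

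\medskip
\noindent\textbf{The Queries Are Far From Independent.} As the dimension grows, the query distribution of a long code test becomes singular with respect to the product of its marginals. The error set of the regularity lemma could then contain every query. Hypercontractivity excludes this for a union of a few boxes, but our error sets have no such form. We exclude it for \emph{all} sets of bounded VC dimension (Theorem~\ref{thm:dec}). The proof combines reverse hypercontractivity \citep{MOS} with a counting argument in the spirit of the $\eps$-net theorem \citep{HW}.

\medskip
\noindent\textbf{The SDP Is Infinite.} An algorithm cannot search all finite subdomains. For amenable CSPs, we show that a constant number of vectors per variable captures all of them. The argument averages dual certificates over the group, and uses a finite-dimensionality phenomenon familiar from the representation theory of oligomorphic groups \citep{Tsankov}. The final rounding step follows the variable folding of \citet{RS}.

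\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Instances.}
We assume $k\ge2$. An instance has a finite set $V$ of variables and constraints $e=(P_e;v_1,\dots,v_k)$, where $P_e\in\Gamma$ and the $v_i$ are distinct. The constraints have positive weights $\omega_e$ that sum to $1$. Variables that occur in no constraint are deleted. A solution is a map $f:V\to D$, and its value is $\sum_e\omega_eP_e(f(v_1),\dots,f(v_k))$.

\medskip
\noindent\textbf{The Basic SDP.}
A solution over a finite set $A\subseteq D$ consists of distributions $\mu_v$ on $A$, distributions $\mu_e$ on $A^k$ with marginals $\mu_{v_1},\dots,\mu_{v_k}$, and vectors $\mathbf b_{v,a}$. For all $e$, all $i,j\in[k]$ and all $a,a'\in A$, they satisfy
\begin{equation}\label{eq:sdp}
\langle \mathbf b_{v_i,a},\mathbf b_{v_j,a'}\rangle=\Pr_{x\sim\mu_e}\{x_i=a,\ x_j=a'\}-\mu_{v_i}(a)\mu_{v_j}(a').
\end{equation}
This is the usual relaxation, with centered vectors. The maximum of $\sum_e\omega_e\E_{\mu_e}P_e$ is $\sdp_A$, and $\sdp=\sup_A\sdp_A$.

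\medskip
\noindent\textbf{VC Dimension.}
We use three standard facts about a family of VC dimension at most $d$ \citep[Chapter 5]{Mat}.
\begin{enumerate}
\item[(V1)] It has at most $(t+1)^d$ traces on any $t$ points.
\item[(V2)] Its dual family, its preimage under a fixed map, and the family of Boolean combinations of boundedly many members all have bounded VC dimension.
\item[(V3)] For every finitely supported probability measure and $\gamma>0$, some $O_{d,\gamma}(1)$ points meet every member of measure greater than $\gamma$. Also, some $O_{d,\gamma}(1)$ members approximate every member up to a symmetric difference of measure $\gamma$.
\end{enumerate}

\noindent\textbf{Unique Games.}
A unique game is a distribution over edges $(u,w,\pi)$, where $u\in U$, $w\in W$, and $\pi$ is a permutation of $[R]$. A labeling $\Lambda:U\sqcup W\to[R]$ satisfies the edge if $\Lambda(u)=\pi(\Lambda(w))$.

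\begin{theorem}[\citealp{UG}]\label{thm:ug}
For every $\zeta>0$ there is an $R$ for which it is NP-hard to distinguish unique games of value at least $1-\zeta$ from those of value at most $\zeta$.
\end{theorem}

\noindent\textbf{Influences and Invariance.}
Let $(\Omega,\mu)$ be a finite probability space and $g:\Omega^R\to\bbR$. Set $\Inf_j(g)=\E\operatorname{Var}_{x_j}g$. The noise operator $T$ resamples each coordinate independently with probability $\eta$. The function $g\mapsto\Inf_j(Tg)^{1/2}$ is a seminorm bounded by $\|g\|_2$, and $\sum_j\Inf_j(Tg)\le\|g\|_2^2/\eta$.

Let $Z_1,\dots,Z_R$ be independent Gaussian processes indexed linearly by functions $\psi:\Omega\to\bbR$, with the same means and covariances as the variables $\psi(x)$, $x\sim\mu$. Let $g[Z]$ be defined by extending $\psi_1\otimes\dots\otimes\psi_R\mapsto\prod_rZ_r(\psi_r)$ linearly.

\begin{theorem}[Invariance Principle; \citealp{Mossel,IM}]\label{thm:inv}
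For every $(\Omega,\mu)$ and all positive $q,L,\eta,\delta$ there is $\tau>0$ such that the following holds for all $R$. If $g:\Omega^R\to[0,1]^q$ has $\Inf_j(Tg_i)\le\tau$ for all $i,j$, and $\Psi:\bbR^q\to\bbR$ is $L$-Lipschitz, then
$|\E\Psi(Tg(x))-\E\Psi((Tg)[Z])|\le\delta$.
\end{theorem}

This form follows from the version for low-degree polynomials by truncating $Tg$ at a large constant degree, because $g\mapsto g[Z]$ preserves the $L^2$ norm.

\section{Proof Overview}\label{sec:overview}

Two statements let us replace an infinite alphabet by a finite one. The first is a form of the known regularity lemma for bounded VC dimension.

\begin{lemma}[Coarse Solutions]\label{lem:coarse}
Let $\Gamma$ have finite VC dimension. For every instance $\calJ$ and $\gamma>0$ there is $M$ with the following property. Given finitely supported distributions $(\nu_v)_{v\in V}$ on $D$, there are
\begin{itemize}
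\item a partition of $D$ into at most $M$ cells, each an intersection of at most $M$ slices; and
\item maps $r_v:D\to D$, for $v\in V$, that are constant on each cell,
\end{itemize}
such that for every constraint $e=(P;v_1,\dots,v_k)$ the error set
\[
B_e=\{a\in D^k:P(a_1,\dots,a_k)\ne P(r_{v_1}(a_1),\dots,r_{v_k}(a_k))\}
\]
has measure at most $\gamma$ under $\nu_{v_1}\times\dots\times\nu_{v_k}$. The sections of $B_e$ in each coordinate direction form a family of VC dimension at most $d'$, where $d'$ depends only on $\Gamma$.
\end{lemma}

It matters that $d'$ does not depend on $\gamma$. The second statement is our main technical tool. A \emph{random map} assigns a finitely supported distribution to each input, and each evaluation draws from it with fresh randomness.

\begin{theorem}[Decoupling]\label{thm:dec}
Let $\mu$ be a distribution of full support on a finite set $\Omega_1\times\dots\times\Omega_k$, and let $\mu^{\times}$ be the product of its marginals. For all $d$ and $\delta>0$ there is $\gamma>0$ such that the following holds for every $R$ and $D$. Let $F_i$ be random maps from $\Omega_i^R$ to $D$, and let $B\subseteq D^k$ have sections of VC dimension at most $d$ in each direction. Then
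\[
\Pr_{x\sim(\mu^\times)^R}\{(F_i(x_i))_{i}\in B\}\le\gamma
\quad\Longrightarrow\quad
\Pr_{x\sim\mu^R}\{(F_i(x_i))_{i}\in B\}\le\delta .
\]
\end{theorem}

We prove both in Section~\ref{sec:dec}. In Section~\ref{sec:hard} we apply them around each vertex of a unique game. The coarse alphabet differs from vertex to vertex, so we use VC dimension once more to decode a labeling. This gives Theorem~\ref{thm:hard}.

Theorems~\ref{thm:alg} and~\ref{thm:res} need gap instances. Section~\ref{sec:tools} builds instances on which no solution beats an independent random assignment, and develops dual certificates for their SDP values. In Sections~\ref{sec:res} and~\ref{sec:alg} we show that these SDP values are large by refuting every certificate to the contrary.

\section{Coarse Solutions and Decoupling}\label{sec:dec}

\subsection{Proof of Lemma~\ref{lem:coarse}}

Let $\gamma'$ be $\gamma$ divided by $k$ times the number of constraints. Fix a constraint $(P;v_1,\dots,v_k)$ and a position $i$. A \emph{context} is a tuple $b\in D^{k-1}$, and $P(b;a)$ denotes the payoff with $a$ inserted in position $i$. By (V2), the sets $\{b:P(b;a)\ne P(b;a')\}$, for $a,a'\in D$, form a family of bounded VC dimension. By (V3), boundedly many contexts meet every such set whose measure under $\prod_{j\ne i}\nu_{v_j}$ exceeds $\gamma'$.

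Choose these contexts for all constraints and positions. Put $a$ and $a'$ in the same cell if they give the same payoff in every chosen context. The cells have the required form. Exchanging two elements of one cell changes the payoff in a random context with probability at most $\gamma'$.

Independently for each $v$ and each cell $C$, draw $r_v(C)$ from $\nu_v$ conditioned on $C$. If $\nu_v(C)=0$, take any element of $C$. Now draw $a_i\sim\nu_{v_i}$ independently, and replace $a_i$ by $r_{v_i}(a_i)$ for $i=1,\dots,k$ in turn. Each $r_{v_i}(a_i)$ has law $\nu_{v_i}$, and the $v_i$ are distinct. So at step $i$ the context has the product law and is independent of $(a_i,r_{v_i}(a_i))$. The step changes the payoff with probability at most $\gamma'$. The expected sum of the measures of all the sets $B_e$ is thus at most $\gamma$, and some choice of the maps achieves this.

Finally, a section of $B_e$ in direction $i$ is a union, over the values $t$ of $P$, of sets $S_t\setminus r_{v_i}^{-1}(S_t')$, where $S_t$ and $S'_t$ are slices. The bound $d'$ follows from (V2). \qed

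\subsection{A Reverse Hypercontractive Inequality}

The following inequality is of the type studied by \citet{MOS}. We include a proof of the form that we need.

\begin{lemma}\label{lem:rev}
For all $\ell\ge1$ and $\beta>0$ there is an integer $C\ge1$ with the following property. Let $y_1,\dots,y_\ell$ be random strings in $Y^R$, with $Y$ finite. Suppose that the columns $(y_{1,r},\dots,y_{\ell,r})$, $r\in[R]$, are independent, and that each takes every value in $Y^\ell$ with probability at least $\beta$. Then for all $g_1,\dots,g_\ell:Y^R\to[0,\infty)$,
\[
\E\prod_jg_j(y_j)^C\ \ge\ \prod_j\big(\E\, g_j(y_j)\big)^C .
\]
\end{lemma}

\begin{proof}
It suffices to treat $R=1$: apply that case to the last column, and use induction on the averaged functions.

We may assume $\E g_j=1$ for all $j$. Let $m=\max_{j,y}g_j(y)-1$, so $0\le m\le1/\beta$. Since $g_j-1$ has mean zero, $|g_j-1|\le m/\beta$. Expand $Z=\prod_j(1+(g_j(y_j)-1))$. The linear terms have mean zero, so $\E Z\ge1-Km^2$ with $K=2^\ell\beta^{-2\ell}$.

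We always have $Z^C\ge1+C(Z-1)$. With probability at least $\beta$, every $g_j$ takes its maximum. Then $Z\ge1+m$, and $Z^C\ge1+C(Z-1)+\binom C2m^2$. Therefore
$\E Z^C\ge1-CKm^2+\beta\binom C2m^2\ge1$ when $C\ge1+2K/\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dec}}

We make the $k$ coordinates independent one at a time. Every intermediate distribution has full support. At each step, the coordinate being detached is one party and the other $k-1$ together are the second party. It is thus enough to prove the following two-party statement, and apply it $k$ times.

Let $\mu$ have full support on $X\times Y$, with marginals $\mu_X,\mu_Y$. Let $F$ and $F'$ be random maps on $X^R$ and $Y^R$. Let $B$ be a relation whose sections $B_a=\{b:(a,b)\in B\}$ have VC dimension at most $d$. Write $\mu=(1+h)\mu^\times$, and for $\theta\in[0,1]$ set
\[
\mu_\theta=(1+\theta h)\mu^\times,\qquad p_\theta=\Pr_{(x,y)\sim\mu_\theta^R}\{(F(x),F'(y))\in B\}.
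\]
We must show that $p_1\le\delta$ whenever $p_0$ is small enough in terms of $\mu$, $d$ and $\delta$.

The function $h$ has mean zero in each of its two arguments. Let $\kappa=\min(1+h)\in(0,1]$ and $\ell=d+1$. Fix a positive integer $N\ge4\ell\max|h|/\kappa$.

\begin{claim}\label{clm:step}
There is $C=C(\mu,d)$ such that whenever $0\le\theta'<\theta=\theta'+1/N\le1$ and $t\ge\ell$,
\[
p_\theta^{\,\ell C}\ \le\ t\,p_{\theta'}+(t+1)^d\Big/\binom t\ell .
\]
\end{claim}

The last term tends to $0$ as $t$ grows. Choosing $t$ first, we see that $p_\theta$ is as small as we like once $p_{\theta'}$ is small enough. So $N$ applications of the claim prove the theorem.

\begin{proof}[Proof of Claim~\ref{clm:step}]
Write $\mu_{\theta'}=(1-\kappa/2)\sigma+(\kappa/2)\mu^\times$, where $\sigma$ is a distribution. We define a joint law of $(z,x,y_1,\dots,y_\ell)$ for one coordinate.
\begin{itemize}
\item With probability $1-\kappa/2$, draw $(x,y)\sim\sigma$ and set $z=y_1=\dots=y_\ell=y$.
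\item With probability $\kappa/2$, set $z=\bot$ and draw $y_1,\dots,y_\ell$ independently from $\mu_Y$. Then draw $x$ with density $1+\frac{2}{\kappa N}\sum_jh(x,y_j)$ with respect to $\mu_X$.
\end{itemize}
This density is at least $1/2$. The law has three properties.
\begin{enumerate}
\item Each pair $(x,y_j)$ has law $\mu_{\theta'}+h\mu^\times/N=\mu_\theta$.
\item Given $z$, the $y_j$ are i.i.d. If $y'$ is a fresh sample from their conditional law, then $(x,y')$ has law $\mu_{\theta'}$.
\item Given $x$, the tuple $(y_1,\dots,y_\ell)$ takes every value with probability at least some $\beta=\beta(\mu,d)>0$.
\end{enumerate}
Take $C$ from Lemma~\ref{lem:rev}, and perform the following experiment with $R$ independent coordinates. Draw $z$, and then draw $t$ strings $y_1,\dots,y_t$ i.i.d.\ given $z$. Let $b_j=F'(y_j)$. Independently, choose a uniformly random set $S\subseteq[t]$ of size $\ell$. Draw $x$ from its conditional law given $z$ and $(y_j)_{j\in S}$, and let $a=F(x)$. Put $S'=\{j\in[t]:b_j\in B_a\}$.

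Condition on $S$, $x$ and $a$. Apply Lemma~\ref{lem:rev} with all functions equal to $g(y)=\Pr\{F'(y)\in B_a\}$. Since $0\le g\le1$, the conditional probability of $S\subseteq S'$ is at least $(\E[g(y_j)\mid x])^{\ell C}$, where $j\in S$. By property 1 and Jensen's inequality,
\[
\Pr\{S\subseteq S'\}\ge p_\theta^{\,\ell C}.
\]
By property 2, $\Pr\{S'\not\subseteq S\}\le t\,p_{\theta'}$. Finally, once $b_1,\dots,b_t$ are fixed, (V1) leaves at most $(t+1)^d$ possibilities for $S'$. The set $S$ is independent of $b_1,\dots,b_t$, so $\Pr\{S=S'\}\le(t+1)^d/\binom t\ell$. The claim follows, since $S\subseteq S'$ implies that $S=S'$ or $S'\not\subseteq S$.
\end{proof}

\section{The Reduction from Unique Games}\label{sec:hard}

We now prove Theorem~\ref{thm:hard}. Let $V$ be the set of variables of $\calJ$, and set $\delta=\eps/4$ and $\eta=\delta/k$. We may assume $\eps<1$. Fix an SDP solution of value at least $c-\delta$ over a finite set $A$. Let $A_v$ be the support of $\mu_v$.

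For a constraint $e$, let $\tilde\mu_e$ be obtained from $\mu_e$ by resampling each $x_i$ from $\mu_{v_i}$, independently with probability $\eta$. It has the same marginals as $\mu_e$, and it has full support on $A_{v_1}\times\dots\times A_{v_k}$.

\medskip
\noindent\textbf{Reduction.} Take a unique game from Theorem~\ref{thm:ug}, with $\zeta\le\delta/k$ to be chosen last. The instance $\calI$ has a variable $(w,v,x)$ for all $w\in W$, $v\in V$ and $x\in A_v^R$. Write $(x\circ\pi)_j=x_{\pi(j)}$. A random constraint is generated as follows.
\begin{tcolorbox}
\begin{itemize}
\item[-] Draw $u$ from its marginal, and $k$ independent edges $(u,w_i,\pi_i)$ conditioned on $u$.
\item[-] Draw a constraint $e=(P_e;v_1,\dots,v_k)$ of $\calJ$, and draw $(x_1,\dots,x_k)\sim\tilde\mu_e^R$.
\item[-] Apply $P_e$ to the variables $(w_i,v_i,x_i\circ\pi_i)$, for $i\in[k]$.
\end{itemize}
\end{tcolorbox}
These variables are distinct because the $v_i$ are. The second step uses a fixed finite distribution. Rounding it to a rational one changes all values by at most $\delta$, so it suffices to prove completeness $c-3\delta$ and soundness $s+3\delta$.

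\medskip
\noindent\textbf{Completeness.} If $\Lambda$ satisfies a $1-\zeta$ fraction of the edges, then $f(w,v,x)=x_{\Lambda(w)}$ has value at least $c-\delta-k\eta-k\zeta\ge c-3\delta$.

\medskip
\noindent\textbf{Soundness.} Suppose that the game has value at most $\zeta$. Let $f$ be any solution with values in $D$. Define the random map $F_{u,v}(x)=f(w,v,x\circ\pi)$, where $(u,w,\pi)$ is a random edge at $u$. The value of $f$ is $\E_u\val_u$, where
\[
\val_u=\sum_e\omega_e\,\E_{x\sim\tilde\mu_e^R}\,P_e\big(F_{u,v_1}(x_1),\dots,F_{u,v_k}(x_k)\big).
\]

\noindent\emph{Step 1: passing to a finite alphabet.} Let $d'$ be as in Lemma~\ref{lem:coarse}. Choose $\gamma$ so that Theorem~\ref{thm:dec} holds with $d'$ and $\delta$ for every $\tilde\mu_e$. Let $M$ be the constant of Lemma~\ref{lem:coarse} for $\calJ$ and $\gamma$.

Fix $u$. Apply the lemma with $\nu_v$ equal to the law of $F_{u,v}(x)$ for $x\sim\mu_v^R$. By Theorem~\ref{thm:dec}, replacing each $F_{u,v}$ by $r_v\circ F_{u,v}$ changes $\val_u$ by at most $\delta$.

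For a set $C\subseteq D$, let $h_{w,v,C}(x)$ be the indicator of $f(w,v,x)\in C$. For each cell $C$ of the partition chosen for $u$, let
\[
g_{v,C}(x)=\Pr\{F_{u,v}(x)\in C\}=\E_{w,\pi}\,h_{w,v,C}(x\circ\pi).
\]
The vector $g_v(x)=(g_{v,C}(x))_C$ is a distribution on cells. Let $\bar P_e(p_1,\dots,p_k)$ be the expectation of $P_e(r_{v_1}(C_1),\dots,r_{v_k}(C_k))$ for independent cells $C_i\sim p_i$. Moving the noise into the functions gives
\begin{equation}\label{eq:valu}
\val_u\le\delta+\sum_e\omega_e\,\E_{x\sim\mu_e^R}\,\bar P_e\big(Tg_{v_1}(x_1),\dots,Tg_{v_k}(x_k)\big).
\end{equation}

\noindent\emph{Step 2: vertices without influential coordinates.} Extend $\bar P_e$ to arbitrary vectors by first projecting each argument onto the simplex. Its Lipschitz constant is bounded in terms of $k$ and $M$. Choose $\tau$ so that Theorem~\ref{thm:inv} applies, with error $\delta$, to such functions on each space $(\operatorname{supp}\mu_e,\mu_e)$. Call $u$ \emph{influential} if $\Inf_j(Tg_{v,C})>\tau$ for some $j$, $v$ and cell $C$.

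Suppose that $u$ is not influential. Draw independent standard Gaussian vectors $\mathbf n_1,\dots,\mathbf n_R$, and for $\psi:A_v\to\bbR$ set
\[
Z^v_r(\psi)=\sum_{a\in A_v}\psi(a)\big(\mu_v(a)+\langle\mathbf b_{v,a},\mathbf n_r\rangle\big).
\]
By \eqref{eq:sdp}, for each $e$ the variables $Z_r^{v_i}(\psi)$ jointly have the same means and covariances as the variables $\psi(x_i)$, $x\sim\mu_e$. So Theorem~\ref{thm:inv} lets us replace $Tg_{v_i}(x_i)$ by $(Tg_{v_i})[Z^{v_i}]$ in \eqref{eq:valu}, at a cost of $\delta$.

The resulting sum is the expected value of a random solution of $\calJ$. That solution projects $(Tg_v)[Z^v]$ onto the simplex, draws a cell $C$ from the projection, and assigns $r_v(C)$ to $v$. Hence $\val_u\le s+2\delta$.

\medskip
\noindent\emph{Step 3: few vertices are influential.} Let $\calC$ be the family of all intersections of at most $M$ slices. It has bounded VC dimension and contains the cells chosen for every $u$. Define
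\[
\mathcal L(w)=\{j\in[R]:\Inf_j(Th_{w,v,C})\ge\tau/2\text{ for some }v\in V\text{ and }C\in\calC\}.
\]
Apply (V3) to the law of $f(w,v,x)$, $x\sim\mu_v^R$. We obtain boundedly many sets $C'$ such that every $C\in\calC$ has $\|h_{w,v,C}-h_{w,v,C'}\|_2^2\le\tau/8$ for one of them. If $\Inf_j(Th_{w,v,C})\ge\tau/2$, then $\Inf_j(Th_{w,v,C'})\ge\tau/8$. For each $v$ and $C'$, at most $8/(\tau\eta)$ coordinates $j$ satisfy this. Thus $|\mathcal L(w)|\le L$, for a constant $L$ that does not depend on $R$ or $\zeta$.

Label each influential $u$ by a coordinate $j$ that witnesses it. Label each $w$ by a random element of $\mathcal L(w)$, or arbitrarily if this set is empty. Influence is convex and is at most $1$ here. So for an influential $u$, at least a $\tau/2$ fraction of its edges have $\pi^{-1}(j)\in\mathcal L(w)$. Therefore
\[
\zeta\ \ge\ \Pr\{u\text{ is influential}\}\cdot\tau/(2L).
\]
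Choose $\zeta\le\delta\tau/(2L)$. Then $u$ is influential with probability at most $\delta$, and $f$ has value at most $s+3\delta$. This proves Theorem~\ref{thm:hard}. \qed

\section{Gap Instances and Certificates}\label{sec:tools}

\subsection{Instances With No Better Solution Than Random}

A \emph{pattern} $\calP$ is a finite weighted list of constraints $e=(P_e;t_1,\dots,t_k)$ on a set of \emph{types}, where a type may be repeated within a constraint. Let
\[
\ind(\calP)=\sup_{(\rho_t)}\ \sum_e\omega_e\,\E\,P_e(a_1,\dots,a_k),
\]
where the $\rho_t$ are finitely supported distributions on $D$ and the $a_i\sim\rho_{t_i}$ are independent.

A \emph{blow-up} of $\calP$ is an instance whose variables have types and whose constraints are \emph{copies} of those of $\calP$. A copy of $e$ has the same payoff as $e$ and variables of types $t_1,\dots,t_k$. The copies of $e$ have total weight $\omega_e$. We also require:
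\begin{equation}\label{eq:pair}
\parbox{0.85\textwidth}{\emph{If two constraints share two variables, then they are copies of the same $e$, and each shared variable has the same position in both.}}
\end{equation}

\begin{lemma}\label{lem:blow}
If $\Gamma$ has finite VC dimension, then for every $\delta>0$ every pattern $\calP$ has a blow-up $\calJ$ with $\opt(\calJ)\le\ind(\calP)+\delta$.
\end{lemma}

\begin{proof}
Take a set $V_t$ of $n$ variables for each type. Give each unordered pair of variables an independent uniformly random label. A label consists of a constraint of $\calP$ and an assignment of distinct positions in $[k]$ to the two variables. A tuple of distinct variables $u_i\in V_{t_i}$ is a copy of $e$ if every pair $\{u_i,u_j\}$ has the label $(e,\ u_i\mapsto i,\ u_j\mapsto j)$. This happens with a probability $\theta>0$ that does not depend on $n$. Give the copies of $e$ equal weights. Property \eqref{eq:pair} holds by construction.

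Consider a box $U_1\times\dots\times U_k$ with $U_i\subseteq V_{t_i}$. The expected number of copies of $e$ in it is $\theta\prod_i|U_i|-O(n^{k-1})$. There are $O(n^2)$ labels, and changing one changes the count by $O(n^{k-2})$. By McDiarmid's inequality, the count deviates from its mean by more than $n^{k-1/4}$ with probability $\exp(-\Omega(n^{3/2}))$. There are $2^{O(n)}$ boxes. So we can fix labels for which every box contains $\theta\prod_i|U_i|\pm o(n^k)$ copies, for every $e$.

Let $f$ be any solution, and let $\rho_t$ be the distribution of $f(u)$ for a uniform $u\in V_t$. Fix $e$. Apply Lemma~\ref{lem:coarse} to a single constraint with payoff $P_e$, with $\nu_i=\rho_{t_i}$ and $\gamma=\delta\theta/4$. We get a function on $V_{t_1}\times\dots\times V_{t_k}$ that is constant on each of at most $M^k$ boxes and differs from the payoff of $f$ on at most $\gamma n^k$ tuples. Its average over the copies of $e$ is within $o(1)$ of its average over all tuples. The exceptional tuples form at most a $\delta/4+o(1)$ fraction of the copies. So the average payoff of the copies is at most $\E P_e(a_1,\dots,a_k)+\delta/2+o(1)$, uniformly in $f$. Sum over $e$ and take $n$ large.
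\end{proof}

\subsection{Bounded Dual Certificates}

Add a dummy element $*$ to $D$, and call the result $D_*$. Payoffs are $0$ whenever an argument is $*$. A function on $D_*^V$ is \emph{quadratic} if it is a sum of functions of at most two variables. It has a unique \emph{expansion}
\[
q(x)=q^{\emptyset}+\sum_uq^u(x_u)+\sum_{\{u,v\}}q^{uv}(x_u,x_v)
\]
in which each term vanishes when one of its arguments is $*$. By inclusion--exclusion, each term is bounded by $4\|q\|_\infty$.

\begin{definition}
A \emph{$c$-certificate} for $\calJ$ consists of a quadratic function $q_e\ge\omega_eP_e$ of the variables of each constraint $e$, and of vectors $\xi_0$ and $\xi_u(a)$ in a real Hilbert space, with $\xi_u(*)=0$, such that
\begin{equation}\label{eq:cert}
\sum_eq_e+S=c\ \text{ on }D_*^V,\qquad\text{where }\ S(x)=\Big\|\xi_0+\sum_u\xi_u(x_u)\Big\|^2 .
\end{equation}
\end{definition}

All terms in \eqref{eq:cert} are nonnegative. So for $c\le1$ we have $0\le q_e\le1$, $\|\xi_0\|\le1$ and $\|\xi_u(a)\|\le2$. We regard $\xi_0$ as a constant function on $D_*$. We identify a certificate with the functions $q_e$ and the positive semidefinite kernel $Q_{uv}(a,b)=\langle\xi_u(a),\xi_v(b)\rangle$, for $u,v\in V\cup\{0\}$.

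\begin{lemma}\label{lem:cert}
If $\sdp(\calJ)<c\le1$, then the $c$-certificates form a nonempty convex set that is compact under pointwise convergence.
\end{lemma}

\begin{proof}
The set is convex, closed and pointwise bounded, and hence compact. We show that it is nonempty.

First let $A\subseteq D$ be finite and nonempty, and put $A_*=A\cup\{*\}$. The functions of the form $\sum_eq_e+S$, with $q_e$ and $S$ as in the definition, form a convex subset of the finite-dimensional space of quadratic functions on $A_*^V$. Suppose that the constant $c$ is not in this subset. Then some nonzero linear functional $\pE$ is at least $\pE[c]$ on it.

The subset is closed under adding the square of a sum of unary functions, so $\pE$ is nonnegative on such squares. In particular, it is nonnegative on the indicators of $x_u=a$. If $\pE[1]=0$, then $\pE$ vanishes on these indicators. By Cauchy--Schwarz it vanishes on their pairwise products, and so $\pE=0$. We may therefore normalize $\pE[1]=1$.

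Now $\sum_e\inf\{\pE q_e:q_e\ge\omega_eP_e\}\ge c$. By linear programming duality, the infimum for $e$ equals $\omega_e\E_{\mu_e}P_e$ for some distribution $\mu_e$ on $A_*^k$ that agrees with $\pE$ on quadratic functions. The covariance matrix of the indicators under $\pE$ is positive semidefinite, so there are vectors satisfying \eqref{eq:sdp}. Merging $*$ with an element of $A$ does not decrease any payoff. Hence $\sdp_A(\calJ)\ge c$, a contradiction.

So a certificate exists over every $A_*$. Extend it to $D_*$ by treating elements outside $A$ as $*$. The extension obeys the bounds above and every requirement, except that $q_e\ge\omega_eP_e$ is guaranteed only on $A_*^k$. As $A$ ranges over the finite subsets of $D$, any cluster point of these extensions is a $c$-certificate.
\end{proof}

\section{Self-Similar CSPs are Approximation Resistant}\label{sec:res}

\subsection{Proof of Theorem~\ref{thm:res}}

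Choose weights $\lambda$ within $\delta$ of the infimum that defines $\alpha(\Gamma)$. Consider the pattern with one type and one constraint of weight $\lambda_P$ for each $P$. Lemma~\ref{lem:blow} gives a blow-up $\calJ$ with $\opt(\calJ)\le\alpha(\Gamma)+2\delta$. By Theorem~\ref{thm:hard}, it suffices to show that $\sdp(\calJ)=1$.

Suppose not, and fix a $c$-certificate with $c<1$. Let $h$ tend to infinity, with $\calJ$ and the certificate fixed. We evaluate functions on $X^h$ through the map $\varphi$ of Definition~\ref{def:self}.

We use the multiscale distribution of \citet{GHMRC} and \citet{CM}. Draw $t\in[h]$ and $z\in X^{t-1}$ uniformly. Under $\mu_P$, the string $x_i$ is $z$, then the letter $(P,i)$, then an independent uniform suffix. Thus $P$ equals $1$ on the support of $\mu_P$. Under the \emph{reference law}, every variable of $\calJ$ receives $z$ followed by an independent uniform suffix. Its marginals are uniform on $X^h$.

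Let $\psi$ be a function from $X^h$ to a Hilbert space, with $\|\psi(x)\|=O(1)$. Write $\psi(z)$ for its average over strings with prefix $z$. These averages form a martingale whose $h$ increments are orthogonal. Hence for every letter $\sigma$,
\begin{equation}\label{eq:mart}
\E_{t,z}\|\psi(z\sigma)-\psi(z)\|^2=O(|X|/h)=o(1).
\end{equation}
So $\E_{\mu_P}\psi(x_i)$ is within $o(1)$ of the uniform mean of $\psi$. Also, for $i\ne j$ and a second such function $\psi'$,
\begin{equation}\label{eq:mart2}
\E_{\mu_P}\langle\psi(x_i),\psi'(x_j)\rangle=\E_{t,z}\big\langle\psi(z(P,i)),\psi'(z(P,j))\big\rangle=\E_{t,z}\langle\psi(z),\psi'(z)\rangle+o(1).
\end{equation}
The last expectation is the corresponding moment under the reference law.

Define a linear functional $\pE$ on quadratic functions, term by term in the expansion. It fixes constants and averages unary terms uniformly. If $u$ and $v$ occur in positions $i$ and $j$ of a constraint with payoff $P$, it averages the term $q^{uv}$ over $(x_i,x_j)\sim\mu_P$. This is well defined by \eqref{eq:pair}. It averages all other binary terms under the reference law.

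On $q_e$, the functionals $\pE$ and $\E_{\mu_{P_e}}$ differ only in the unary terms. So $\pE q_e\ge\omega_e-o(1)$. The binary terms of $S$ are $2\langle\xi_u(x_u),\xi_v(x_v)\rangle$. By \eqref{eq:mart2}, $\pE S$ is within $o(1)$ of the mean of $S$ under the reference law, which is nonnegative. Applying $\pE$ to \eqref{eq:cert} gives $c\ge1-o(1)$, a contradiction. \qed

\subsection{Geometry and Trees}

\begin{proof}[Proof of Corollary~\ref{cor:geo}]
The slices are semialgebraic sets of bounded complexity, so their VC dimension is finite \citep[Chapter 5]{Mat}. For each $P$, choose a tuple $(a_{(P,1)},\dots,a_{(P,k)})$ in the interior of $\{P=1\}$. Set $\varphi(x)=\sum_{t=1}^h\theta^ta_{x_t}$ for a small $\theta>0$. Suppose that $x_1,\dots,x_k$ are as in Definition~\ref{def:self}. After a translation and a scaling, $\varphi(x_i)$ becomes $a_{(P,i)}+O(\theta)$, so the payoff is $1$.
\end{proof}

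\noindent\textbf{A Point in a Triangle.} Let $q_n\binom n4$ be the least number of convex quadruples among $n$ points in general position in the plane. This is the rectilinear crossing number of $K_n$, and $q_*=\lim q_n$; see \citet{SW}, who relate $q_*$ to Sylvester's four-point problem. Every nonconvex quadruple has exactly one point inside the triangle of the others. So uniform distributions on optimal sets give $\alpha\ge(1-q_*)/4$. Conversely, sample $n$ points from any $\rho$ and perturb them into general position. This preserves strict containment, so $\alpha\le(1-q_n)/4$ for every $n\ge4$.

\medskip
\noindent\textbf{Trees.} Let $D$ be the set of infinite strings over $\{0,1\}$, or over $\mathbb N$ for trees of unbounded degree. A phylogenetic payoff depends on the ordered tree spanned by $k$ distinct strings, and has maximum $1$. We set it to $0$ on tuples with repetitions. Ties can then be broken without loss, so the optimum is the usual one. Each slice is a union of boundedly many lexicographic intervals, so the VC dimension is finite. For self-similarity, choose a tuple of payoff $1$ for each $P$, truncate all its strings at a length where they are distinct, and let $\varphi$ concatenate these blocks and pad with zeros. This recovers the theorem of \citet{CM}. Ordering CSPs are the case $d=1$ of Corollary~\ref{cor:geo}.

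\section{The Algorithms}\label{sec:alg}

\subsection{A Universal Kernel}

Let $G$ be a group that preserves the payoffs and has finitely many orbits on $D^k$. We let it fix $*$. With the topology of pointwise convergence, $G$ is \emph{amenable} if each continuous affine action of $G$ on a nonempty compact convex subset of a locally convex space has a fixed point.

The next lemma does not use amenability. It says that one kernel of constant size accounts for all invariant positive semidefinite kernels. Inner products of matrices are entrywise.

\begin{lemma}\label{lem:kernel}
There are constants $m,C$ and maps $\kappa_1,\dots,\kappa_m$ from $D_*$ to the unit ball of a Hilbert space with the following properties. The matrix $K(a,b)=(\langle\kappa_i(a),\kappa_j(b)\rangle)_{i,j}$ is $G$-invariant. For every finite family of maps $\xi_u$ whose kernel $Q_{uv}(a,b)=\langle\xi_u(a),\xi_v(b)\rangle$ is $G$-invariant, there is a positive semidefinite matrix $Y$ with $m\times m$ blocks $Y_{uv}$ such that
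\[
Q_{uv}(a,b)=\langle Y_{uv},K(a,b)\rangle\qquad\text{and}\qquad\|Y_{uv}\|_1\le C\|Q_{uv}\|_\infty .
\]
\end{lemma}

\begin{proof}
Each invariant kernel defines an orthogonal representation of $G$ on the closed span of its vectors, by $g\,\xi_u(a)=\xi_u(ga)$. Let $\calH$ be the direct sum of these representations over all invariant kernels. Let $\calF$ be the space of equivariant maps $\xi:D_*\to\calH$. Give it the norm $\|\xi\|^2=\sum_a\|\xi(a)\|^2$, where $a$ ranges over orbit representatives. We may regard every family $(\xi_u)$ as lying in $\calF$.

Let $\ev_a:\calF\to\calH$ be evaluation at $a$, and set $M(a,b)=\ev_a^*\ev_b$. Then
\[
\langle\xi,M(a,b)\xi'\rangle=\langle\xi(a),\xi'(b)\rangle .
\]
The operator $M(a,b)$ depends only on the orbit of $(a,b)$. So the span $\calA$ of these operators is finite-dimensional. It is closed under adjoints, and it contains the identity, which is the sum of $M(a,a)$ over orbit representatives.

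We claim that $\calA$ is closed under products. We have $M(a,b)M(b',c)=0$ unless $b$ and $b'$ are in the same orbit, and in that case we may assume $b'=b$. Now $\ev_b\ev_b^*$ is the orthogonal projection onto the vectors fixed by the stabilizer $G_b$. By the mean ergodic theorem of \citet{AB}, this projection is a strong limit of convex combinations of elements of $G_b$. Since $\ev_a^*\,g\,\ev_c=M(a,gc)$, the product $M(a,b)M(b,c)$ is a strong limit of elements of $\calA$. It therefore lies in $\calA$.

Choose finitely many elements of $\calF$ such that no nonzero member of $\calA$ annihilates them all. They generate a finite-dimensional $\calA$-invariant subspace. Let $\kappa_1,\dots,\kappa_m$ be an orthonormal basis of it. Restriction to this subspace is an injective map $r:\calA\to\bbR^{m\times m}$ that preserves products and adjoints, and $r(M(a,b))=K(a,b)$.

Let $Y_{uv}$ be the unique element of $r(\calA)$ with $\langle Y_{uv},r(X)\rangle=\langle\xi_u,X\xi_v\rangle$ for all $X\in\calA$. Taking $X=M(a,b)$ gives the formula for $Q_{uv}$. The norm bound holds because $Y'\mapsto\max_{a,b}|\langle Y',K(a,b)\rangle|$ is a norm on the finite-dimensional space $r(\calA)$.

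The matrix $Y$ is symmetric. Let $\Pi$ be the projection onto its negative eigenspaces. Since $\Pi$ is a polynomial in $Y$, its blocks have the form $r(X_{uv})$. The block operator $(X_{uv})$ is self-adjoint and idempotent. Hence $\langle Y,\Pi\rangle=\sum_{u,v}\langle\xi_u,X_{uv}\xi_v\rangle\ge0$. But $\langle Y,\Pi\rangle$ is the sum of the negative eigenvalues of $Y$, so there are none.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}, Part I}

Let $\delta>0$ be small. Constants hidden by $O(\cdot)$ depend only on $\Gamma$ and $G$. We use an extra variable $0$, whose value is always $*$.

\medskip
\noindent\textbf{Relaxation.} For each constraint $e$ of $\calI$ we seek a distribution $p_e$ on the orbits of $D^k$. For each variable $u$ we seek a distribution $p_u$ on the orbits of $D$, and the marginals of $p_e$ must be the corresponding $p_u$. Each $u\in V\cup\{0\}$ also has vectors $y_{u,1},\dots,y_{u,m}$. For all $e$ and all $u,v\in e\cup\{0\}$, possibly equal, we require
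\begin{equation}\label{eq:relax}
\big(\langle y_{u,i},y_{v,j}\rangle\big)_{i,j}=\E_{x\sim p_e}K(x_u,x_v).
\end{equation}
The objective is $\sum_e\omega_e\E_{p_e}P_e$. A solution $f$ of $\calI$ gives a feasible point of the same value, with $y_{u,i}=\kappa_i(f(u))$. Using a fixed rational approximation of $K$, we find in polynomial time a point of value at least $\opt(\calI)-\delta$ that satisfies \eqref{eq:relax} up to $\delta$ in each entry.

\medskip
\noindent\textbf{Rounding.} Apply a random Gaussian projection to dimension $O(\delta^{-3})$. Call $e$ \emph{good} if every inner product on the left of \eqref{eq:relax} for $e$ moves by at most $\delta$. By Chebyshev's inequality, the other constraints have expected weight at most $\delta$. Repeat until their weight is at most $2\delta$.

Round each projected vector to the nearest point of a fixed $\delta$-net of the ball of radius $2$. Round each $p_u$ to a fixed $\delta$-net of distributions. The rounded data of $u$ is its \emph{type}, and the number of possible types is a constant. The good constraints, with variables replaced by types and weights renormalized, form a pattern $\calP$.

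For a family $(\rho_t)$, consider the vector of expected payoffs indexed by all $(P;t_1,\dots,t_k)$. These vectors form a bounded subset of a space of constant dimension. So there is a fixed finite list of families, with rational probabilities, one of which achieves $\ind(\calP)-\delta$ whatever $\calP$ is. The algorithm chooses the best family in the list. It then draws each variable independently from the distribution of its type. The expected value is at least $\ind(\calP)-3\delta$.

\begin{claim}\label{clm:sdp}
Every blow-up $\calJ$ of $\calP$ has $\sdp(\calJ)\ge\opt(\calI)-O(\delta)$.
\end{claim}

By Lemma~\ref{lem:blow} and the claim, $\ind(\calP)+\delta\ge s_\Gamma(\opt(\calI)-O(\delta))$. This proves part I when $\delta$ is small enough.

\begin{proof}[Proof of Claim~\ref{clm:sdp}]
From now on $u$, $v$ and $e$ refer to $\calJ$. Each variable inherits $p_u$ and $y_{u,i}$ from its type, and each constraint inherits $p_e$ from the constraint that it copies. Then \eqref{eq:relax} and the marginal conditions hold up to $O(\delta)$, and
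\begin{equation}\label{eq:obj}
\sum_e\omega_e\E_{p_e}P_e\ge\opt(\calI)-O(\delta).
\end{equation}
Let $\sdp(\calJ)<c\le1$. It suffices to show that $c\ge\opt(\calI)-O(\delta)$. The group $G$ acts continuously and affinely on the set of $c$-certificates. By Lemma~\ref{lem:cert} and amenability, there is a certificate in which all $q_e$ and $Q_{uv}$ are invariant.

We first bound its total size. Fix a finite set $D_0\subseteq D_*$ such that $D_0^k$ meets every orbit on $D_*^k$. Average \eqref{eq:cert} over independent uniform $x_u\in D_0$. Since $q_e$ is nonnegative and invariant, $\E q_e\ge|D_0|^{-k}\|q_e\|_\infty$. Since $\xi_u(*)=0$ and $\|\xi_u(a)\|$ depends only on the orbit of $a$,
\[
\E S\ \ge\ \sum_u\E\|\xi_u(x_u)-\E\xi_u\|^2\ \ge\ |D_0|^{-2}\sum_u\max_a\|\xi_u(a)\|^2 .
\]
So $\sum_e\|q_e\|_\infty$ and $\sum_{u\in V}\|Q_{uu}\|_\infty$ are $O(1)$. Comparing the expansions of the two sides of \eqref{eq:cert}, we get for distinct $u,v\in V$ that
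\[
2Q_{uv}(a,b)=-\sum_eq_e^{uv}(a,b),\qquad 2Q_{0u}(*,a)+Q_{uu}(a,a)=-\sum_eq^u_e(a).
\]
Hence $\sum_{u,v\in V\cup\{0\}}\|Q_{uv}\|_\infty=O(1)$. Moreover, $Q_{uv}=0$ for distinct $u,v\in V$ that share no constraint. Let $Y$ be the matrix from Lemma~\ref{lem:kernel}. Then $\sum_{u,v}\|Y_{uv}\|_1=O(1)$, and $Y_{uv}=0$ for these pairs.

Define $\pE$ on the functions $q_e$ and $S$, term by term in their expansions. It fixes constants and averages a unary term at $u$ under $p_u$. It averages a nonzero binary term at $\{u,v\}$ under $p_e$, for any $e$ that contains both variables. By \eqref{eq:pair}, the choice of $e$ does not matter. The marginal conditions give
\[
\pE q_e\ \ge\ \E_{p_e}q_e-O(\delta)\|q_e\|_\infty\ \ge\ \omega_e\E_{p_e}P_e-O(\delta)\|q_e\|_\infty .
\]
Next, $S=\sum_{u,v\in V\cup\{0\}}\langle Y_{uv},K(x_u,x_v)\rangle$. Let $\Sigma$ be the Gram matrix of all the vectors $y_{u,i}$. By \eqref{eq:relax},
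\[
\pE S\ \ge\ \langle Y,\Sigma\rangle-O(\delta)\sum_{u,v}\|Y_{uv}\|_1\ \ge\ -O(\delta),
\]
because $Y$ and $\Sigma$ are positive semidefinite. Apply $\pE$ to \eqref{eq:cert} and use \eqref{eq:obj}. This gives $c\ge\opt(\calI)-O(\delta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}, Part II}

Suppose that the VC dimension is infinite. Then the slices for one fixed payoff, position and value shatter sets of every size $m$. Take $m$ shattered elements and any $m$ contexts. On these at most $km$ points we can realize $2^{m^2}$ different payoff tables. But $D_{km}$ realizes at most $|D_{km}|^{km}=2^{O(m\log m)}$ tables, a contradiction.

Given an instance $\calI$ with $n$ variables, estimate $\sdp_{D_n}(\calI)$ up to $\eps/3$. This takes polynomial time, as the program has polynomial size and the uniform solution is a relative interior point with inverse-polynomial slack. Accept if the estimate is at least $c+\eps/2$. If $\opt(\calI)\ge c+\eps$, then some optimal solution lies in $D_n$, and we accept. If we accept, then $\sdp(\calI)\ge c$, so $\opt(\calI)\ge s_\Gamma(c)>s$. \qed

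\section{When the VC Dimension is Infinite}

We prove Theorem~\ref{thm:conv}. Since $E$ has infinite VC dimension, every finite $0/1$ matrix is the matrix of $E$ on suitable rows and columns from $D$.

A \emph{block} is a tuple of variables $(x_1,\dots,x_5,y_1,\dots,y_5)$. Under a solution, its \emph{matrix} in $\mathbb F_2^{5\times5}$ records which pairs $(x_i,y_j)$ lie in $E$. For each $H\in\mathbb F_2^{5\times5}$, let $P_H$ be the predicate on two blocks which says that their matrices sum to $H$. These predicates form $\Gamma$. Let $s=2^{-24}$.

\medskip
\noindent\textbf{The Gap Instance.} Take $N$ disjoint blocks. For each pair of blocks, add a constraint $P_H$ with an independent uniform $H$. For each of the $2^{25N}$ choices of matrices, the $\binom N2$ constraints hold independently with probability $2^{-25}$. By Hoeffding's inequality and a union bound, some such instance $\calJ$ has $\opt(\calJ)\le s$.

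Choose elements $a(\sigma)$ for $\sigma\in\mathbb F_2^5$, and $b(j,t)$ for $j\in[5]$ and $t\in\mathbb F_2$, such that $E(a(\sigma),b(j,t))$ holds exactly when $\sigma_j+t=1$. A \emph{random block} has $x_i=a(\sigma_i)$ and $y_j=b(j,t_j)$, for uniform $\sigma_1,\dots,\sigma_5,t\in\mathbb F_2^5$. Row $i$ of its matrix is $\sigma_i+t$.

For a constraint $P_H$, draw the first block at random. For the second, draw $t'$ uniformly and set $\sigma'_i=\sigma_i+t+t'+H_i$, where $H_i$ is row $i$ of $H$. The constraint always holds. The second block is itself a random block, and each of its variables is independent of each variable of the first. So all pair marginals agree with the distribution in which the $N$ blocks are independent random blocks. That distribution supplies vectors for \eqref{eq:sdp}, and $\sdp(\calJ)=1$.

\medskip
\noindent\textbf{The Algorithm.} Given any instance $\calI$, introduce a bit $z(x,y)$ for every ordered pair of variables. Each constraint gives $25$ equations $z(x_i,y_j)+z(x_i',y_j')=H_{ij}$. Estimate the value of the relaxation of \citet{GW} for this weighted system, up to $\eps$. Accept if the estimate is at least $1-2\eps$. We accept whenever $\opt(\calI)\ge1-\eps$.

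If we accept, then hyperplane rounding gives bits that violate an $O(\sqrt\eps)$ fraction of the equations. For small $\eps$, constraints of total weight at least $1/2$ have all their equations satisfied. Declare each variable a row or a column at random. Choose values in $D$ that realize $z$ on all row--column pairs. The $20$ variables of a constraint all receive their intended roles with probability $2^{-20}$. Hence $\opt(\calI)\ge2^{-21}>s+\eps$. \qed

\section{Conclusion}

Finite VC dimension is enough to turn SDP integrality gaps into hardness, and for first-order theories it is also necessary. The approximation resistance of orderings and trees then has a short explanation: these domains have finite VC dimension and contain copies of their satisfying configurations at every scale.

Two questions remain open here. First, our matching algorithms need amenability, a polynomial domain or self-similarity. We do not know whether the gap curve can be achieved for every semialgebraic CSP. Second, all our hardness results lose $\eps$ in completeness, so they do not address perfectly satisfiable instances.

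\end{document}
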